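\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\CA}{$C^*$-algebra}
\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{{\rm id}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ol}{\overline}
\newcommand{\wT}{\widetilde T}
\newcommand{\num}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip{\it Proof:}\ }
\newcommand{\QED}{\hfill$\Box$}

\title{Simple nuclear $C^*$-algebras without the\\ Universal Coefficient Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the separable simple nuclear $\Z$-stable \CA s with traces, unital or not, without assuming the Universal Coefficient Theorem (UCT). A $KK$-equivalence $\kappa$ from $A$ to $B$ and an isomorphism $\gamma$ of the cones of traces are induced by an isomorphism $A\cong B$ if and only if they preserve the scale and satisfy one equation,
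$$[j_B]\circ\kappa=[\gamma],$$
in $KK$-theory with coefficients in a uniform tracial completion. The equation always holds after tensoring with the Gong--Lin algebra $\Z_0$, so these tensor products are classified by $KK$-theory and traces alone. If the rationalization of $A$ satisfies the UCT, the equation reduces to the usual compatibility of traces with $K_0$.
\end{abstract}

\section{Introduction}

The Elliott program seeks to recover a simple nuclear \CA\ from its $K$-theory and its traces. H. Lin carried this out for the unital separable simple nuclear \CA s of tracial rank at most one which satisfy the UCT (\cite[10.10]{Ln}). The condition on the tracial rank has since been weakened to absorption of the Jiang--Su algebra $\Z$ (\cite{GLN}, \cite{EGLN}, \cite{TWW}, \cite{CETWW}; see also \cite{CGSTW}), and the unit has been dispensed with (\cite{GL1}, \cite{GL2}). The UCT is assumed in all these classification theorems. Whether every separable nuclear \CA\ satisfies it is an open problem.

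For purely infinite algebras there is a classification which does not depend on this problem: by the Kirchberg--Phillips theorem (\cite{Ph}), every $KK$-equivalence between stable Kirchberg algebras comes from an isomorphism. In the finite case, C. Schafhauser proved that a unital homomorphism between unital separable simple nuclear $\Z$-stable algebras which is invertible in $KK$-theory and on traces is approximately unitarily equivalent to an isomorphism (\cite{Sc2}). He conjectured that a unit-preserving $KK$-equivalence and a homeomorphism of traces, compatible on $K_0$, should be enough (\cite[Conjecture D]{Sc2}). He also asked for a modified compatibility condition in case this is too optimistic.

We determine the exact condition for all separable simple nuclear $\Z$-stable \CA s with traces. Suppose first that the traces of $A$ and $B$ are bounded and that the tracial state spaces are compact. Let $j_B:B\to\ol B$ be the inclusion of $B$ in its uniform tracial completion. This completion depends only on the simplex $T(B)$. We show that every continuous affine map $\gamma:T(B)\to T(A)$ has a well defined class $[\gamma]\in KK(A,\ol B)$, and we call a pair $(\kappa,\gamma)$, with $\kappa\in KK(A,B)$, {\it compatible} if
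$$[j_B]\circ\kappa=[\gamma].$$
In general one first passes to hereditary subalgebras (see 3.5). The main result, Theorem 7.5, is the following.

\medskip
{\it Let $A$ and $B$ be separable simple nuclear $\Z$-stable \CA s with nonzero traces, let $\kappa\in KK(A,B)$ be invertible, and let $\gamma$ be an isomorphism of their cones of traces. There is an isomorphism $A\to B$ inducing $\kappa$ and $\gamma$ if and only if $(\kappa,\gamma)$ is compatible, $\gamma$ preserves the norms of traces, and either both algebras are nonunital, or both are unital and $\kappa_*[1_A]=[1_B]$.}
\medskip

Together with the Kirchberg--Phillips theorem, this covers every separable simple nuclear $\Z$-stable \CA. There are two consequences in which $\ol B$ does not appear.

\smallskip
(A) Let $\Z_0$ be the stably projectionless analogue of $\Z$ from \cite{GL1}. For {\it arbitrary} separable simple nuclear $A$ and $B$ with nonzero traces, $A\otimes\Z_0\cong B\otimes\Z_0$ if and only if $A$ and $B$ are $KK$-equivalent and their scaled cones of traces are isomorphic (Theorem 7.6). Under the UCT this is due to G. Gong and Lin.

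\smallskip
(B) Schafhauser's conjecture and its nonunital version hold whenever $A\otimes Q$ satisfies the UCT, where $Q$ is the universal UHF-algebra. More generally, they hold whenever $A\otimes Q$ is $KK$-equivalent to the tensor product of a UCT algebra and an arbitrary finite strongly self-absorbing algebra (Theorem 7.8).

\smallskip
We do not prove the conjecture in full; see 7.10. The recent preprint \cite{X}, on strongly outer actions on unital algebras, also contains an isomorphism theorem which does not assume the UCT (Theorem 5.9 there). For the trivial group it appears to overlap with the unital case of Theorem 7.5, and we claim no priority for that case. To our knowledge the stably projectionless case and the statements (A) and (B) are new.

The proof has an existence part and a uniqueness part. Both concern the lifting problem
$$
\begin{array}{ccccccccc}
 & & & & & & A & & \\
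 & & & & & \swarrow_{\Phi} & \downarrow_{\theta} & & \\
0&\to&J&\to&\fB&\to&\ol B&\to&0,
\end{array}
$$
where $\fB$ consists of paths in $B$ which converge in the uniform $2$-norm. The use of absorption to solve such problems is the trace-kernel method of \cite{Sc1} and \cite{CGSTW}, and we rely on G. Szab\'o's $KK$-uniqueness theorem \cite{Sz}. A lifting is an asymptotic morphism. To turn it into a homomorphism we use invariance under reparametrization, an idea of Kirchberg and Phillips (\cite{Ph}, \cite{Ga2}). Compatibility provides a $KK$-class with values in a homotopy pullback, and this class selects a lifting with the required invariance. The construction of inverses follows \cite{Sc2}.

The definition of $[\gamma]$, and statement (B), rest on a separate fact: homomorphisms into $\ol B$ which are approximately unitarily equivalent in the $2$-norm have the same $KK$-class. We prove this by an Eilenberg swindle in an analogue of the Breuer ideal of a II$_\infty$ factor. For nuclear domains satisfying the UCT, related uniqueness results are in \cite{HW}.

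Section 2 records the results on tracial completions and Cuntz semigroups that we use. Section 3 constructs $[\gamma]$. Section 4 studies the algebras of paths. Sections 5 and 6 contain the uniqueness and existence theorems, and Section 7 contains the classification.

\medskip
We use the following notation.

(i) $A^+$ is $A$ with a new unit adjoined, and $\K$ is the algebra of compact operators. Cuntz subequivalence is written $a\lesssim b$.

(ii) $T(A)$ is the set of tracial states. $\wT(A)$ is the cone of densely finite lower semicontinuous traces, with pointwise convergence on the Pedersen ideal. The {\it scale} is $\Sigma_A(\tau)=\|\tau\|\in[0,\infty]$, and $d_\tau(a)=\lim_n\tau(a^{1/n})$ for $a\ge0$. Tracial states are extended to $A^+$ by $\tau(1)=1$.

(iii) For $S$ separable and $E$ arbitrary, $KK(S,E)$ is the direct limit of $KK(S,E_0)$ over the separable subalgebras $E_0\subset E$. This functor of $E$ is homotopy invariant, stable and split exact. If $S$ is nuclear, it takes every extension to a six-term exact sequence (\cite{Bl}, \cite[Appendix B]{CGSTW}). Kasparov products are written as compositions.

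(iv) If $I$ is an ideal of $E$ and $\phi,\psi:S\to E$ are homomorphisms which agree modulo $I$, then $[\phi,\psi]\in KK(S,I)$ is the class of this Cuntz pair. Its image in $KK(S,E)$ is $[\phi]-[\psi]$.

(v) For $\phi,\psi:A\to B$ we write $\phi\sim\psi$ if there is a continuous path of unitaries $u_t\in B^+$ with $u_t\phi(a)u_t^*\to\psi(a)$ for all $a$. This equivalence relation is preserved by composition. Equivalent maps agree in $KK$-theory and on traces.

\section{Tracial completions}

\num{2.1. Definition}
Let $\cA$ be the class of separable simple nuclear $\Z$-stable \CA s $B$ with $\wT(B)\ne\{0\}$. Let $\cA_c$ consist of those $B\in\cA$ for which every $\tau\in\wT(B)$ is bounded and $T(B)$ is compact. Every unital member of $\cA$ is in $\cA_c$.

For $B\in\cA_c$ put $\|b\|_2=\sup_{\tau\in T(B)}\tau(b^*b)^{1/2}$. The {\it uniform tracial completion} $\ol B$ is the algebra of norm-bounded $\|\cdot\|_2$-Cauchy sequences in $B$, modulo the $\|\cdot\|_2$-null sequences. Its unit ball is $\|\cdot\|_2$-complete. It is unital, since an increasing approximate unit of $B$ is $\|\cdot\|_2$-Cauchy by Dini's theorem. Each $\tau\in T(B)$ extends to $\ol B$, and $\tau\mapsto\tau(x)$ is continuous for $x\in\ol B$. A homomorphism $\theta$ from $A$ to $B$ or to $\ol B$ {\it induces} $\gamma:T(B)\to T(A)$ if $\tau\circ\theta=\gamma(\tau)$ for all $\tau\in T(B)$.

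\num{2.2.}
Let $A,B\in\cA_c$ and $M=\ol B$. Then $M$ is an amenable factorial tracially complete algebra with property $\Gamma$, and it has complemented partitions of unity (\cite{CETWW}, \cite{TC}). We use the following consequences.

(a) Every continuous affine map $\gamma:T(B)\to T(A)$ is induced by a homomorphism $A\to M$. This homomorphism extends $\|\cdot\|_2$-continuously to $\ol A$ and is unique up to approximate unitary equivalence in $\|\cdot\|_2$. If $\gamma$ is a homeomorphism, the extension can be chosen to be an isomorphism $\ol A\to M$. (See \cite[Theorem D]{TC} and the intertwining argument which proves Theorem C there.)

(b) $M$ has real rank zero (\cite[Theorem A]{ET}). If $p,q\in M$ are projections and $\tau(p)\le\tau(q)$ for all $\tau\in T(B)$, then $p$ is equivalent to a subprojection of $q$. If equality holds for all $\tau$, then $p$ and $q$ are equivalent (\cite{TC}).

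(c) Let $M^\infty$ be the quotient of $\ell^\infty(M)$ by the $\|\cdot\|_2$-null sequences, and let $S\subset M^\infty$ be separable and self-adjoint. Every unitary in $M^\infty\cap S'$ is of the form $e^{ih}$ with $h=h^*\in M^\infty\cap S'$ and $\|h\|\le\pi$ (\cite[Proposition 2.1]{CETW}).

In particular, every unitary of $M$ is a $\|\cdot\|_2$-limit of exponentials $e^{ih}$ with $h=h^*$ and $\|h\|\le\pi$. For such $h$, functional calculus gives
\begin{equation}\label{log}
\|h\|_2\le\tfrac\pi2\|e^{ih}-1\|_2 .
\end{equation}

\num{2.3.}
We also use the following facts about Cuntz semigroups.

(a) Let $D$ be separable, exact and $\Z$-stable, and let $a,b\in D_+$ with $a$ full. If $d_\tau(b)\le\frac12d_\tau(a)$ for all $\tau\in\wT(D)$, then $b\lesssim a$. This combines almost unperforation (\cite{Ro2}), \cite[Proposition 6.2]{ERS}, and the fact that quasitraces on exact algebras are traces (\cite{Ha}, \cite{BK}).

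(b) Let $B\in\cA$ and let $f$ be a continuous linear function on $\wT(B)$ which is strictly positive away from $0$. There is a nonunital hereditary subalgebra $B_0\subset B\otimes\K$ with $\|\tau|_{B_0}\|=f(\tau)$ for all $\tau$. It belongs to $\cA_c$, and $T(B_0)=\{\tau:f(\tau)=1\}$.

(c) Let $B\in\cA$. Two finitely generated projective Hilbert $B$-modules with the same class in $K_0(B)$ are isomorphic. Two countably generated Hilbert $B$-modules which are not finitely generated projective are isomorphic if they have the same rank at every $\tau\in\wT(B)$.

Statements (b) and (c) follow from the computation of the Cuntz semigroup of $B$ (\cite[Section 6]{ERS}, \cite{TT}), from stable rank one (\cite{Ro2}, \cite{FLL}), and from \cite[Theorem 3]{CEI}.

\num{2.4. Remark}
Suppose that $B\in\cA_c$ is unital. Write $B\cong B\otimes\Z$ and take a positive $h\in1\otimes\Z$ whose spectral measure is Lebesgue measure on $[0,1]$ (\cite[Theorem 2.1]{Ro2}). Then $B'=\ol{hBh}$ is a nonunital member of $\cA_c$, and $B'\subset B$ is a $KK$-equivalence. Since $\|1-h^{1/n}\|_2\to0$, the two algebras have the same tracial states and the same completion.

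\section{The $KK$-class of a map of traces}

Fix $B\in\cA_c$ and put $M=\ol B$. Let $I$ be the norm closure in $\ell^\infty(M)$ of the ideal of sequences $(x_k)_{k\ge0}$ with $\sum_k\|x_k\|_2<\infty$.

Consider the sequences $\xi=(\xi_k)_{k\ge0}$ in $M$ for which $\sum_k\|\xi_k\|_2^2<\infty$ and the partial sums of $\sum_k\xi_k^*\xi_k$ are norm-bounded. For two such sequences, the partial sums of $\sum_k\xi_k^*\eta_k$ are norm-bounded, and
$$\Big\|\sum_{k=m}^n\xi_k^*\eta_k\Big\|_2^2\le\Big\|\sum_{k=m}^n\xi_k^*\xi_k\Big\|\,\sum_{k=m}^n\|\eta_k\|_2^2 .$$
So they have a $\|\cdot\|_2$-limit $\langle\xi,\eta\rangle\in M$. Let $H$ be the Hilbert $M$-module obtained by completion. The algebra $\ell^\infty(M)$ acts diagonally on $H$ by adjointable operators, and the unilateral shift $V$ is an adjointable isometry.

\num{3.1. Lemma}
{\it The ideal $I$ acts on $H$ by compact operators.}

\pf
It is enough to treat a positive $x=(x_k)$ with $\sum\|x_k\|_2<\infty$. Let $\ep>0$. By real rank zero, the hereditary subalgebra generated by $(x_k-\ep)_+$ contains a projection $p_k$ with $\|x_k-p_kx_k\|\le2\ep$. For $\tau\in T(B)$,
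$$\tau(p_k)\le d_\tau((x_k-\ep)_+)\le\ep^{-2}\|x_k\|_2^2 .$$
It suffices to show that $p=(p_k)$ is compact. Finitely supported sequences are compact, so we may assume that $\sum_k\sup_\tau\tau(p_k)\le1$. By 2.2(b) and induction, there are partial isometries $\xi_k$ with $\xi_k\xi_k^*=p_k$ whose initial projections are mutually orthogonal. Then $\xi=(\xi_k)\in H$, and $\xi_k\xi_l^*=0$ for $k\ne l$. Hence $p\eta=\xi\langle\xi,\eta\rangle$ for all $\eta\in H$.
\QED

\num{3.2. Lemma}
{\it Let $S$ be a separable \CA, and let $\theta$ and $\Theta_t$, $t\ge0$, be homomorphisms from $S$ to $M$. Suppose that, for all $a$ in a set with dense linear span, $t\mapsto\Theta_t(a)$ is uniformly norm-continuous and
$$\sum_{k\ge0}\ \sup_{k\le t\le k+1}\|\Theta_t(a)-\theta(a)\|_2<\infty .$$
Then $[\Theta_0]=[\theta]$ in $KK(S,M)$.}

\pf
For $0\le r\le1$ define $\Lambda_r,\Lambda:S\to\ell^\infty(M)$ by $\Lambda_r(a)=(\Theta_{k+r}(a))_k$ and $\Lambda(a)=(\theta(a))_k$. The hypotheses say that $r\mapsto\Lambda_r(a)-\Lambda(a)$ is a continuous path in $I$, first for the given $a$ and then for all $a$. Therefore $y_r=[\Lambda_r,\Lambda]\in KK(S,I)$ does not depend on $r$.

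Let $\Sigma:I\to\K(H)$ be the homomorphism given by 3.1, and let $c:M\to\K(H)$ be the action on the coordinate $k=0$. Splitting off this coordinate identifies $I$ with $M\oplus I$. Under this identification $y_0=([\Theta_0]-[\theta],\,y_1)$ and $\Sigma(m,x)=c(m)+V\Sigma(x)V^*$. Conjugation by an isometry of the multiplier algebra acts trivially on $KK(S,\K(H))$, by the usual rotation in $2\times2$ matrices. Hence
$$\Sigma_*y_0=c_*([\Theta_0]-[\theta])+\Sigma_*y_1 .$$
Since $y_0=y_1$, the first term on the right is zero.

The map $c$ identifies $M$ with a full corner of $\K(H)$. The separable subalgebras of $\K(H)$ which contain $c(1)$ as a full projection are cofinal, and their corners are cofinal in $M$. So $c_*$ is an isomorphism.
\QED

\num{3.3. Theorem}
{\it Let $S$ be a separable \CA. If two homomorphisms $\theta',\theta:S\to M$ are approximately unitarily equivalent in $\|\cdot\|_2$, then $[\theta']=[\theta]$ in $KK(S,M)$.}

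\pf
Let $(a_j)$ be dense in the unit ball of $S$. For each $k\ge0$ there are a finite subset $G_k$ of this ball and $\delta_k>0$ with the following property. If $w\in M$ is a unitary with $\|[w,\theta(a)]\|_2<2\delta_k$ for $a\in G_k$, then there is $h=h^*\in M$ with
$$\|h\|\le\pi,\qquad\|w-e^{ih}\|_2<2^{-k},\qquad\|[h,\theta(a_j)]\|_2<2^{-k}\quad(j\le k).$$
Indeed, a sequence of counterexamples would contradict 2.2(c). We may take $G_k$ increasing and containing $a_j$ for $j\le k$, and $\delta_k\le2^{-k}$ decreasing.

Call a unitary $u$ {\it $k$-good} if $\|u\theta'(a)u^*-\theta(a)\|_2<\delta_k$ for $a\in G_k$. The $k$-good unitaries form a nonempty $\|\cdot\|_2$-open subset of the unitary group. Let $u_0$ be $0$-good. Given a $k$-good $u_k$, choose a $(k+1)$-good $u'$. The property above applies to $w=u'u_k^*$ and gives a self-adjoint element $h_k$. Now approximate $we^{-ih_k}$ in $\|\cdot\|_2$ by $e^{ih_k'}$, with $\|h_k'\|\le\pi$, so closely that $\|e^{ih_k'}-1\|_2<2^{-k}$ and
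$$u_{k+1}=e^{ih_k'}e^{ih_k}u_k$$
is $(k+1)$-good. By (\ref{log}), $\|h_k'\|_2\le\pi2^{-k-1}$.

Put $u(k+r)=e^{irh_k'}e^{irh_k}u_k$ for $0\le r\le1$, and $\Theta_t=\Ad\,u(t)\circ\theta'$. The path $u$ is Lipschitz in norm. For $j\le k$,
$$\|\Theta_{k+r}(a_j)-\theta(a_j)\|_2\le\delta_k+\|[h_k,\theta(a_j)]\|_2+2\|h_k'\|_2\le(2+\pi)2^{-k}.$$
By 3.2, $[\theta]=[\Theta_0]=[\theta']$.
\QED

\num{3.4. Corollary}
{\it The traces in $T(B)$ separate the elements of $K_0(M)$, and $K_1(M)=0$.}

\pf
Note that $M_n(M)$ is the completion of $M_n(B)\in\cA_c$. The first assertion therefore follows from 2.2(b), and for the second it suffices to consider a unitary $w\in M$. Put $u_0=1$. By 2.2(c), choose successively $h_k=h_k^*$ with $\|h_k\|\le\pi$ such that $u_{k+1}=e^{ih_k}u_k$ satisfies $\|u_{k+1}-w\|_2<2^{-k}$. By (\ref{log}), $\sum\|h_k\|_2<\infty$. Put $u(k+r)=e^{irh_k}u_k$. Lemma 3.2 applies to $S=C(\mathbb T)$, $\Theta_t(f)=f(u(t))$ and $\theta(f)=f(w)$, the hypotheses being satisfied by the Laurent monomials. So $[w]=[u_0]=0$.
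\QED

\num{3.5. Definition}
Let $A,B\in\cA_c$ and let $\gamma:T(B)\to T(A)$ be continuous and affine. Define $[\gamma]\in KK(A,\ol B)$ to be the class of any homomorphism inducing $\gamma$. This makes sense by 2.2(a) and 3.3. For $\kappa\in KK(A,B)$, the pair $(\kappa,\gamma)$ is {\it compatible} if $[j_B]\circ\kappa=[\gamma]$. A pair induced by a homomorphism $\phi:A\to B$ is compatible, since $j_B\circ\phi$ induces $\gamma$.

Now let $A,B\in\cA$, let $\kappa\in KK(A,B)$, and let $\gamma:\wT(B)\to\wT(A)$ be an isomorphism of topological cones. A {\it reduction} is a pair of hereditary subalgebras $A_0\subset A\otimes\K$ and $B_0\subset B\otimes\K$, both in $\cA_c$, such that $\gamma$ maps $T(B_0)$ onto $T(A_0)$. Reductions exist by 2.3(b). By Morita equivalence, a reduction gives $\kappa_0\in KK(A_0,B_0)$ and $\gamma_0:T(B_0)\to T(A_0)$. We call $(\kappa,\gamma)$ {\it compatible} if $(\kappa_0,\gamma_0)$ is compatible for some reduction. For invertible $\kappa$, the proof of 7.5 shows that this then holds for every reduction.

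\section{Algebras of paths}

In this section and the next, and in 6.1 and 6.2, $B\in\cA_c$ is nonunital and $M=\ol B$.

\num{4.1. Definition}
We use two parameter spaces,
$$Y_1=[0,\infty)\qquad{\rm and}\qquad Y_2=\{(s,t):0\le s\le t\}.$$
For $y\in Y_2$ let $s(y)$ and $t(y)$ be the coordinates, and for $y\in Y_1$ let $s(y)=t(y)=y$. Limits in $y$ are taken as $s(y)\to\infty$. The function $t$ is proper, and $t\ge s$.

Let $\fB_i$ be the algebra of bounded continuous functions $b:Y_i\to B$ which have a $\|\cdot\|_2$-limit $q(b)\in M$, modulo those with $\|b(y)\|\to0$. Linear interpolation of Cauchy sequences shows that $q$ is surjective. So we have extensions
$$0\to J_i\to\fB_i\stackrel{q}{\to}M\to0 .$$
Let $\iota:B\to\fB_i$ be the inclusion of the constant functions. Define $\sigma,\sigma':\fB_1\to\fB_2$ by $(\sigma b)(s,t)=b(s)$ and $(\sigma'b)(s,t)=b(t)$. Both maps commute with $q$ and with $\iota$. We extend $q$ unitally to $\fB_i^+$.

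\num{4.2. Lemma}
{\it Let $x\in\fB_i^+$ be positive with $\inf_{\tau\in T(B)}\tau(q(x))>0$. Then $b\lesssim x$ for every positive $b\in J_i$.}

\pf
We may represent $x$ and $b$ by functions whose values are positive contractions. Let $\ep>0$. It suffices to prove that $b'=(b-\ep)_+\lesssim x$. Choose $\delta,c>0$ such that $x'=(x-\delta)_+$ satisfies $\tau(q(x'))\ge2c$ for all $\tau$. Since $d_\tau(b'(y))\le\ep^{-2}\|b(y)\|_2^2$, there is $s_0$ such that, on $Y'=\{y:s(y)\ge s_0\}$,
$$\tau(x'(y))\ge c\quad{\rm and}\quad d_\tau(b'(y))\le c/4\qquad(\tau\in T(B)).$$
Choose a positive contraction $e\in B$ with $\tau(e)\ge1-c/4$ for all $\tau$. For $n\ge0$ put
$$g_n(y)=\max(0,1-|t(y)-n|),\qquad K_n=\{y\in Y':|t(y)-n|\le1\},\qquad\ep_n=2^{-n}.$$
Starting with $z_{-1}=0$, we construct $z_n\in C_0(Y',B)$ such that
\begin{equation}\label{zn}
z_n^*z_n=(g_nb'-\ep_n)_+,\qquad z_n(y)\in\ol{x'(y)B},\qquad\|z_{n-1}^*z_n\|^2\le\ep_n .
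\end{equation}

Suppose that $z_{n-1}$ is given. If $K_n$ is empty, take $z_n=0$. Otherwise put
$$w=z_{n-1}z_{n-1}^*,\qquad k=1-\min(w/\ep_n,1),\qquad a=k\,x'^{1/2}e\,x'^{1/2}k .$$
We have $d_\tau(w(y))\le d_\tau(b'(y))\le c/4$, and therefore
$$\tau(a(y))\ge\tau(x'(y))-\tau(1-e)-d_\tau(w(y))\ge c/2 .$$
In particular $a$ is full in the $\Z$-stable nuclear algebra $D=C(K_n,B)$. Every trace in $\wT(D)$ is bounded, because its restriction to the constant functions is bounded. The tracial states of $D$ lie in the closed convex hull of the functionals $d\mapsto\tau(d(y))$. Hence every $\mu\in T(D)$ satisfies
$$d_\mu(g_nb')\le c/4\le\mu(a)/2\le d_\mu(a)/2 .$$
By 2.3(a), $g_nb'\lesssim a$ in $D$. So there is $z_n\in\ol{aD}$ with $z_n^*z_n=(g_nb'-\ep_n)_+$. It vanishes where $g_n$ does, and we extend it by zero. Since $k(y)-1\in\ol{x'(y)B}$, the second condition in (\ref{zn}) holds. Since $(w-\ep_n)_+k=0$, we have $\|z_n^*wz_n\|\le\ep_n$, which is the third.

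Put $z=\sum_nz_n$. At each point at most two consecutive terms are nonzero, so (\ref{zn}) gives $\|z(y)^*z(y)-b'(y)\|\to0$. After multiplication by a cut-off function of $s(y)$, the function $z$ defines an element of $J_i$ with $z^*z=b'$. For $f(r)=\min(r/\delta,1)$ we have $f(x)x'=x'$, and hence $f(x)z=z$. Thus $b'=z^*f(x)z\le\delta^{-1}z^*xz\lesssim x$.
\QED

\num{4.3. Definition}
Let $A$ be a separable nuclear \CA. A homomorphism $\theta:A\to M$ is {\it tracially faithful} if its unital extension $\theta^+:A^+\to M$ has the property that $\tau\circ\theta^+$ is faithful for every $\tau\in T(B)$. This holds if $A$ is simple and nonunital and each $\tau\circ\theta$ is nonzero, because $A$ is then an essential ideal of $A^+$.

Fix such a $\theta$. Put $E_i=q^{-1}(\theta(A))\subset\fB_i$ and $p=\theta^{-1}\circ q$, so that
$$0\to J_i\to E_i\stackrel{p}{\to}A\to0$$
is exact. A {\it lifting} is a homomorphism $\Phi:A\to E_i$ with $p\circ\Phi=\id_A$. A separable subalgebra $E\subset E_i$ with $p(E)=A$ is {\it large} if, with $J=E\cap J_i$, the algebra $\ol{xJx}$ is stable and full in $J$ for every positive $x\in E^+\setminus J$. Taking $x=1$ shows that $J$ is then stable.

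\num{4.4. Lemma}
{\it Every separable subset of $E_i$ lies in a large subalgebra.}

\pf
By tracial faithfulness and compactness of $T(B)$, Lemma 4.2 applies to every positive $x\in E_i^+\setminus J_i$. Start with a separable subalgebra $F_1$ which contains the given set and maps onto $A$. Given $F_n$, choose countable dense sets of positive elements $x\in F_n^+$ and $b\in F_n\cap J_i$. For every such $x$ and $b$, every rational $\delta>0$ with $(x-\delta)_+\notin J_i$, and every $m$, adjoin an element $z\in J_i$ with $\|z^*(x-\delta)_+z-b\|<1/m$. Let $F_{n+1}$ be the algebra so generated.

Put $E=\ol{\bigcup F_n}$ and $J=E\cap J_i=\ol{\bigcup(F_n\cap J_i)}$. Every positive $x\in E^+\setminus J$ is within $\delta$ of one of the chosen elements $x'$, for some rational $\delta$ with $(x'-\delta)_+\notin J$. Then $(x'-\delta)_+\lesssim x$ in $E^+$. It follows that $b\lesssim x$ in $E^+$ for all $b\in J_+$. In particular $\ol{xJx}$ is full in $J$.

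Let $b\in\ol{xJx}$ be positive and let $\ep>0$. Put $k=1-\min(b/\ep,1)$. The element $kxk$ lies in $\ol{xE^+x}$ and not in $J$, so $b\lesssim kxk$. Hence $(b-\ep)_+=z^*z$, where $zz^*$ is in the hereditary subalgebra generated by $kxk$. Then $z\in\ol{xJx}$ and $(b-\ep)_+zz^*=0$. By the criterion of Hjelmborg and R\o rdam (\cite[2.1 and 2.2]{HR}), $\ol{xJx}$ is stable.
\QED

\num{4.5.}
Let $E$ be large and $J=E\cap J_i$. The unitization of the extension $0\to J\to E\to A\to0$ is purely large, and $A$ is nuclear. So the extension is absorbing (\cite[Theorem 6]{EK}, in the nonunital form of \cite{Ga1}), and each splitting defines an absorbing representation in the multiplier algebra of $J$ (\cite{Th}). This has the following consequences.

(a) If the class of the extension in ${\rm Ext}(A,J)=KK^1(A,J)$ is zero, then the extension splits.

(b) If $\Psi:A\to E$ is a splitting and $y\in KK(A,J)$, there is a splitting $\Phi$ with $[\Phi,\Psi]=y$. This is the $KK$-existence theorem for absorbing representations (\cite[Section 5]{CGSTW}).

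(c) If $\Phi$ and $\Psi$ are splittings with $[\Phi,\Psi]=0$ in $KK(A,J)$, there is a continuous path of unitaries $v_r\in1+J$, $r\ge0$, with $v_0=1$ and $v_r\Phi(a)v_r^*\to\Psi(a)$ for all $a$ (\cite[Theorem A]{Sz}).

\section{A uniqueness theorem}

We keep the notation of 4.3.

\num{5.1. Theorem}
{\it Let $\Phi,\Psi:A\to E_i$ be liftings with $[\Phi]=[\Psi]$ in $KK(A,E_i)$. There is a continuous unitary-valued function $v:Y_i\to1+B$ such that $\|v(y)-1\|_2\to0$ and $\Ad\,v\circ\Phi=\Psi$.}

\pf
By 4.4 there is a large subalgebra $E$, containing both ranges, such that $[\Phi]=[\Psi]$ in $KK(A,E)$. Put $J=E\cap J_i$. By split exactness $[\Phi,\Psi]=0$ in $KK(A,J)$, so 4.5(c) gives a path $v_r$. Since $v_0=1$, it lifts to a path $\tilde v_r$, continuous in the supremum norm, of continuous unitary-valued functions $Y_i\to1+B$ with $\|\tilde v_r(y)-1\|_2\to0$ for each $r$.

Let $(a_j)_{j\ge1}$ be dense in the unit ball of $A$. Represent $\Phi(a_j)$ and $\Psi(a_j)$ by functions $\Phi_j$ and $\Psi_j$ of norm at most one. Put
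\begin{align*}
\ep(r)&=\sum_j2^{-j}\|v_r\Phi(a_j)v_r^*-\Psi(a_j)\|,\\
\Delta(r,y)&=\sum_j2^{-j}\|\tilde v_r(y)\Phi_j(y)\tilde v_r(y)^*-\Psi_j(y)\| .
\end{align*}
Then $\ep(r)\to0$, and $\limsup_y\Delta(r,y)\le\ep(r)$ for each $r$. By compactness of $[0,m]$ there are numbers $s_1<s_2<\cdots$, tending to infinity, such that
$$\Delta(r,y)\le\ep(r)+1/m\quad{\rm and}\quad\|\tilde v_r(y)-1\|_2\le1/m\qquad(r\le m,\ s(y)\ge s_m).$$
Choose a continuous function $r(s)\ge0$, tending to infinity, with $r(s)\le m$ for $s\le s_{m+1}$. Then $v(y)=\tilde v_{r(s(y))}(y)$ has the required properties.
\QED

\section{The existence theorems}

\num{6.1. Lemma}
{\it If $\lambda\in KK(A,E_1)$ and $[p]\circ\lambda=[\id_A]$, then $\lambda$ is the class of a lifting.}

\pf
By 4.4, $\lambda$ comes from some $\lambda'\in KK(A,E)$ with $E$ large. Put $J=E\cap J_1$. Since $[\id_A]$ lifts to $\lambda'$, its boundary in $KK^1(A,J)$ vanishes. This boundary is the class of the extension, so 4.5(a) gives a splitting $\Psi$. The difference $\lambda'-[\Psi]$ comes from some $y\in KK(A,J)$. The splitting $\Phi$ given by 4.5(b) satisfies $[\Phi]=\lambda'$.
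\QED

\medskip
Call $\lambda\in KK(A,E_1)$ {\it stationary} if $[p]\circ\lambda=[\id_A]$ and $[\sigma]\circ\lambda=[\sigma']\circ\lambda$ in $KK(A,E_2)$.

\num{6.2. Theorem}
{\it Let $\lambda$ be stationary. There are a lifting $\Phi:A\to E_1$ with $[\Phi]=\lambda$, a $\|\cdot\|_2$-convergent continuous path of unitaries $u(t)\in1+B$, and a homomorphism $\phi:A\to B$ such that
$$\Ad\,u\circ\Phi=\iota\circ\phi .$$
In particular, $j_B\circ\phi=\Ad\,U\circ\theta$ for the unitary $U=q(u)\in M$.}

\pf
Let $\Phi$ be given by 6.1. Let $(a_j)$ be dense in $A$, and represent $\Phi(a_j)$ by a function $\Phi_j$. The liftings $\sigma'\circ\Phi$ and $\sigma\circ\Phi$ have the same class. By 5.1 there are unitaries $v(s,t)\in1+B$, continuous in $(s,t)$, such that
$$\|v(s,t)\Phi_j(t)v(s,t)^*-\Phi_j(s)\|\to0\quad{\rm and}\quad\|v(s,t)-1\|_2\to0$$
as $s\to\infty$, uniformly in $t\ge s$. In particular $v(s,s)$ asymptotically commutes with $\Phi_j(s)$. Replacing $v(s,t)$ by $v(s,s)^*v(s,t)$, we may assume that $v(s,s)=1$.

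Choose $s_1<s_2<\cdots$, tending to infinity, so that both displayed quantities are at most $2^{-n}$ for $s=s_n$, $t\ge s_n$ and $j\le n$. Put $u(t)=1$ for $t\le s_1$, and
$$u(t)=v(s_1,s_2)\cdots v(s_{n-1},s_n)\,v(s_n,t)\qquad(s_n\le t\le s_{n+1}).$$
This path is continuous. For $s_n\le t\le s_{n+1}$ and $j\le n$,
$$\|u(t)-u(s_n)\|_2\le2^{-n},\qquad\|u(t)\Phi_j(t)u(t)^*-u(s_n)\Phi_j(s_n)u(s_n)^*\|\le2^{-n}.$$
So $u$ converges in $\|\cdot\|_2$, and $u(t)\Phi_j(t)u(t)^*$ converges in norm. Thus the homomorphism $\Ad\,u\circ\Phi$ maps each $a_j$, and hence all of $A$, into $\iota(B)$.
\QED

\num{6.3. Theorem}
{\it Let $A$ be a separable nuclear \CA, let $B\in\cA_c$, and let $\theta:A\to\ol B$ be tracially faithful. Suppose that $\kappa\in KK(A,B)$ satisfies $[j_B]\circ\kappa=[\theta]$. Then there are a homomorphism $\phi:A\to B$ and a unitary $U\in\ol B$ such that
$$[\phi]=\kappa\qquad{and}\qquad j_B\circ\phi=\Ad\,U\circ\theta .$$}

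\pf
By 2.4 we may assume that $B$ is nonunital. Put $M=\ol B$. For an algebra $D$ with a homomorphism $\pi:D\to M$, form the homotopy pullback
$$P(D)=\{(d,f,a)\in D\oplus C([0,1],M)\oplus A:\ f(0)=\pi(d),\ f(1)=\theta(a)\}.$$
We use it for $(B,j_B)$ and for $(\fB_i,q)$. The extension
$$0\to C_0((0,1),M)\to P(B)\to B\oplus A\to0$$
is the pullback along $j_B\oplus\theta$ of the extension with quotient map $C([0,1],M)\to M\oplus M$. The boundary map of the latter vanishes on diagonal elements, since they lift to constant paths. By hypothesis, $(\kappa,[\id_A])$ is sent to the diagonal element $([\theta],[\theta])$. Hence $(\kappa,[\id_A])$ lifts to a class $\mu\in KK(A,P(B))$.

Define $e_i:E_i\to P(\fB_i)$ by $e_i(b)=(b,q(b),p(b))$, where the middle entry is a constant path. This is a morphism of extensions of $A$. On the ideals it is the inclusion
$$J_i\subset\{(b,f):f(0)=q(b),\ f(1)=0\},$$
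whose quotient is the contractible algebra $C_0([0,1),M)$. By the five lemma, $e_i$ induces an isomorphism on $KK(A,\cdot)$. Let $\lambda_i\in KK(A,E_i)$ be the unique class with
$$[e_i]\circ\lambda_i=[P(\iota)]\circ\mu .$$
Then $[p]\circ\lambda_i=[\id_A]$, and the image of $\lambda_i$ in $KK(A,\fB_i)$ is $[\iota]\circ\kappa$.

We have $P(\sigma)\circ e_1=e_2\circ\sigma$ and $P(\sigma)\circ P(\iota)=P(\iota)$, and the same identities hold for $\sigma'$. By uniqueness of $\lambda_2$,
$$[\sigma]\circ\lambda_1=\lambda_2=[\sigma']\circ\lambda_1 .$$
So $\lambda_1$ is stationary. Theorem 6.2 gives $\phi$ and $U$, and $[\iota]\circ[\phi]=[\iota]\circ\kappa$ in $KK(A,\fB_1)$.

It remains to see that $\iota$ is injective on $KK(A,\cdot)$. The algebra $\fB_1$ is the quotient of an algebra of functions by the contractible ideal $C_0([0,\infty),B)$. So the quotient map is an isomorphism on $KK(A,\cdot)$, and evaluation at $0$ provides a left inverse for $\iota_*$. Hence $[\phi]=\kappa$.
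\QED

\section{The classification theorem}

Let $A,B\in\cA_c$. We call $\phi:A\to B$ {\it tracially invertible} if $j_B\circ\phi=\Theta\circ j_A$ for an isomorphism $\Theta:\ol A\to\ol B$ which induces a homeomorphism $T(B)\to T(A)$. The next lemma adapts \cite[Lemma 3.1]{Sc2}.

\num{7.1. Lemma}
{\it Let $A,B\in\cA_c$ be nonunital. Suppose that $\phi:A\to B$ is tracially invertible and that $[\phi]$ is invertible. Then there is a tracially invertible $\psi:B\to A$ with $\psi\circ\phi\sim\id_A$.}

\pf
We use Sections 4--6 with $A$ as the target. The map $\theta=\Theta^{-1}\circ j_B:B\to\ol A$ is tracially faithful, and $\theta\circ\phi=j_A$. Let $E_i=q^{-1}(\theta(B))$ and $E_1'=q^{-1}(j_A(A))\subset E_1$. The inclusion $\iota:A\to E_1'$ of the constant functions is a lifting of $j_A$. Put
$$\lambda=[\iota]\circ[\phi]^{-1}\in KK(B,E_1).$$
Since $p\circ\iota=\phi$ and $\sigma\circ\iota=\sigma'\circ\iota$, this class is stationary. By 6.2 there are a lifting $\Psi:B\to E_1$ with $[\Psi]=\lambda$, a path $u$, and a homomorphism $\psi:B\to A$ with $\Ad\,u\circ\Psi=\iota\circ\psi$. Since $j_A\circ\psi=\Ad\,q(u)\circ\Theta^{-1}\circ j_B$, the map $\psi$ is tracially invertible.

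Both $\Psi\circ\phi$ and $\iota$ are liftings of $j_A$. The class $[\Psi\circ\phi,\iota]\in KK(A,J_1)$ has image $\lambda\circ[\phi]-[\iota]=0$ in $KK(A,E_1)$. The extension $E_1$ is split by $\Psi$, so this class is itself zero. Therefore $[\Psi\circ\phi]=[\iota]$ in $KK(A,E_1')$. By 5.1, $\Psi\circ\phi=\Ad\,v\circ\iota$ for a path of unitaries $v$. Hence $\iota\circ\psi\circ\phi=\Ad(uv)\circ\iota$, which says that $\psi\circ\phi\sim\id_A$.
\QED

\medskip
The following asymptotic form of Elliott's intertwining argument is well known (compare \cite[2.3.5]{Ro1} and \cite{Ga2}). We include the short proof.

\num{7.2. Lemma}
{\it Let $A$ and $B$ be separable, and let $\phi:A\to B$ and $\psi:B\to A$ satisfy $\psi\circ\phi\sim\id_A$ and $\phi\circ\psi\sim\id_B$. Then $\phi\sim\alpha$ for an isomorphism $\alpha:A\to B$.}

\pf
Choose paths with $\Ad\,u_t\circ\psi\circ\phi\to\id_A$ and $\Ad\,v_t\circ\phi\circ\psi\to\id_B$, and put $w_t=v_t\phi(u_t)^*$. For $a\in A$ and $b\in B$,
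$$\|[w_t,\phi(a)]\|\to0\qquad{\rm and}\qquad\|w_t^*bw_t-\phi(u_t\psi(b)u_t^*)\|\to0 .$$
Let $(a_j)$ and $(b_j)$ be dense sequences, and put $W_0=1$ and $F_1=\{a_1\}$. Given $W_{n-1}$ and $F_n$, choose $s_n$ such that $\|[w_{s_n}^*w_t,\phi(a)]\|<2^{-n}$ for $a\in F_n$ and $t\ge s_n$. Next choose $t_n>s_n$ so large that $W_n=W_{n-1}w_{s_n}^*w_{t_n}$ satisfies
$$\|W_n^*b_jW_n-\phi(a_{n,j})\|<2^{-n}\qquad(j\le n)$$
for some $a_{n,j}\in A$. Form $F_{n+1}$ by adding $a_{n+1}$ and the $a_{n,j}$ to $F_n$.

Concatenate the paths $W_{n-1}w_{s_n}^*w_t$, $s_n\le t\le t_n$, to a path $W(r)$. Then $\Ad\,W(r)\circ\phi$ converges pointwise to a homomorphism $\alpha$. It is injective because $\phi$ is. It is surjective because $\|\alpha(a_{n,j})-b_j\|\le2^{1-n}$.
\QED

\num{7.3. Theorem}
{\it Let $A,B\in\cA_c$ be nonunital, let $\kappa\in KK(A,B)$ be invertible, and let $\gamma:T(B)\to T(A)$ be an affine homeomorphism. The pair $(\kappa,\gamma)$ is induced by an isomorphism if and only if it is compatible.}

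\pf
Necessity was noted in 3.5. Suppose that the pair is compatible. By 2.2(a) there is an isomorphism $\Theta:\ol A\to\ol B$ inducing $\gamma$. The map $\theta=\Theta\circ j_A$ is tracially faithful, and $[\theta]=[\gamma]=[j_B]\circ\kappa$. By 6.3 there is a tracially invertible $\phi:A\to B$ which induces $\kappa$ and $\gamma$.

Lemma 7.1 gives a tracially invertible $\psi$ with $\psi\circ\phi\sim\id_A$. Then $[\psi]=\kappa^{-1}$, so 7.1 applies again and gives $\phi'$ with $\phi'\circ\psi\sim\id_B$. Now $\phi\sim\phi'\circ\psi\circ\phi\sim\phi'$, and so $\phi\circ\psi\sim\id_B$. By 7.2, $\phi\sim\alpha$ for an isomorphism $\alpha$, which also induces $\kappa$ and $\gamma$.
\QED

\medskip
Let $A,B\in\cA$. We say that $(\kappa,\gamma)$ {\it preserves the scale} if $\Sigma_A\circ\gamma=\Sigma_B$ and either $A$ and $B$ are both nonunital, or they are both unital and $\kappa_*[1_A]=[1_B]$. An $A$-$B$ imprimitivity bimodule $X$ induces an invertible class in $KK(A,B)$ and an isomorphism $\gamma:\wT(B)\to\wT(A)$, determined by $\gamma(\tau)({}_A\langle\xi,\xi\rangle)=\tau(\langle\xi,\xi\rangle_B)$.

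\num{7.4. Lemma}
{\it A pair $(\kappa,\gamma)$ is induced by an isomorphism $A\to B$ if and only if it preserves the scale and is induced by an imprimitivity bimodule.}

\pf
Only sufficiency needs proof. Let $X$ be such a bimodule, so that $A\cong\K(X)$. The rank of the Hilbert $B$-module $X$ at $\tau$ is $\Sigma_A(\gamma(\tau))=\Sigma_B(\tau)$, which is the rank of the module $B$. In the nonunital case neither module is finitely generated projective. In the unital case both are, and $[X]=\kappa_*[1_A]=[1_B]$. By 2.3(c), $X\cong B$ in either case. The left action then gives an isomorphism $A\to\K(B)=B$ whose bimodule is $X$.
\QED

\num{7.5. Theorem}
{\it Let $A$ and $B$ be separable simple nuclear $\Z$-stable \CA s with nonzero densely finite traces. Let $\kappa\in KK(A,B)$ be invertible, and let $\gamma:\wT(B)\to\wT(A)$ be an isomorphism of topological cones.

{\rm(1)} The pair $(\kappa,\gamma)$ is induced by an isomorphism $A\otimes\K\to B\otimes\K$ if and only if it is compatible.

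{\rm(2)} It is induced by an isomorphism $A\to B$ if and only if it is compatible and preserves the scale.}

\pf
Fix any reduction $(A_0,B_0)$. By 2.4 we may take $A_0$ and $B_0$ nonunital without changing the equation $[j_{B_0}]\circ\kappa_0=[\gamma_0]$. By 7.3, this equation holds if and only if $(\kappa_0,\gamma_0)$ is induced by an isomorphism. The pair $(\kappa_0,\gamma_0)$ preserves the scale, so by 7.4 this happens if and only if it is induced by an $A_0$-$B_0$ imprimitivity bimodule. Composing with the canonical Morita equivalences, we see that the equation holds if and only if $(\kappa,\gamma)$ is induced by an $A$-$B$ imprimitivity bimodule. This last condition does not depend on the reduction. Now (2) is 7.4. So is (1), since the scale of a stable algebra is infinite at every nonzero trace.
\QED

\medskip
We turn to cases in which compatibility can be checked without reference to $\ol B$. The algebra $\Z_0$ of \cite{GL1} is a nonunital member of $\cA_c$ with a unique tracial state. It is $KK$-equivalent to $\mathbb C$, and its trace vanishes on $K_0(\Z_0)\cong\mathbb Z$.

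\num{7.6. Theorem}
{\it Let $A$ and $B$ be separable simple nuclear \CA s with nonzero densely finite traces. Then $A\otimes\Z_0\cong B\otimes\Z_0$ if and only if $A$ and $B$ are $KK$-equivalent and
$$(\wT(A),\Sigma_A)\cong(\wT(B),\Sigma_B).$$
Any choice of these two equivalences is induced by an isomorphism.}

\pf
Tensoring with $\Z$ or $\Z_0$ changes neither the $KK$-equivalence class nor the scaled cone of traces. This gives necessity, and it allows us to assume that $A,B\in\cA$. Tensoring a reduction for $A$ and $B$ with $\Z_0$ gives a reduction for $A\otimes\Z_0$ and $B\otimes\Z_0$.

We claim that $[j_{C\otimes\Z_0}]=0$ for every $C\in\cA_c$. Let $N=\ol{\Z_0}$. Since $\Z_0$ is $KK$-equivalent to $\mathbb C$, the class $[j_{\Z_0}]$ is determined by its action on $K_0$. This action is zero by 3.4. So there is a separable algebra $S$ with $\Z_0\subset S\subset N$ such that the inclusion $\Z_0\to S$ is zero in $KK$-theory. Let $(e_n)$ and $(e_n')$ be approximate units of $\Z_0$ and $C$. The $\|\cdot\|_2$-limits of $c\otimes e_n$ and $e_n'\otimes z$ define commuting homomorphisms from $C$ and $\Z_0$ into $\ol{C\otimes\Z_0}$. The second is $\|\cdot\|_2$-isometric, so it extends to $N$. As $C$ is nuclear, $j_{C\otimes\Z_0}$ factors through the map $C\otimes\Z_0\to C\otimes S$, whose class is zero. This proves the claim.

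For our reduction, the left side of the compatibility equation is zero by the claim. The right side is the class of $\Theta\circ j_{A_0\otimes\Z_0}$ for an isomorphism $\Theta$ of the completions, so it is zero as well. Apply 7.5(2).
\QED

\medskip
The UCT problem reduces to simple nuclear algebras of tracial rank zero (\cite{Da}). Thus the algebras in 7.6 all satisfy the UCT only if every separable nuclear \CA\ does.

Say that a separable nuclear $A$ has {\it property} (R) if $A\otimes Q$ is $KK$-equivalent to $C\otimes D$, where $C$ is separable and nuclear and satisfies the UCT, and $D$ is finite and strongly self-absorbing. No UCT is required of $D$. Taking $D=\Z$ shows that $A$ has property (R) if $A\otimes Q$ satisfies the UCT.

\num{7.7. Lemma}
{\it Suppose that $A$ has property {\rm(R)}, $B\in\cA_c$, and $x\in KK(A,\ol B)$. If $\tau(x_*g)=0$ for all $\tau\in T(B)$ and $g\in K_0(A)$, then $x=0$.}

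\pf
Put $M=\ol B$. By 3.4, $x$ is zero on $K_*(A)$. Since $K_*(A)$ is countable, $x$ comes from some $x_0\in KK(A,S)$, with $S\subset M$ separable, which is zero on $K_*(A)$. Let $\beta\in KK(C\otimes D,A\otimes Q)$ be invertible, and put
$$z=(x_0\otimes\id_Q)\circ\beta\in KK(C\otimes D,S\otimes Q).$$
The class $z$ is zero on $K$-theory, and $K_*(S\otimes Q)$ is divisible. By the UCT for $C$, the restriction $z_C=z\circ[\id_C\otimes1_D]$ is zero.

The two factor embeddings $D\to D\otimes D$ are asymptotically unitarily equivalent (\cite[Theorem 2.2]{DW}, with \cite{Wi}). Therefore, in $KK(C\otimes D,S\otimes Q\otimes D)$,
\begin{align*}
[\id\otimes1_D]\circ z&=(z\otimes\id_D)\circ[\id_C\otimes\id_D\otimes1_D]\\
&=(z\otimes\id_D)\circ[\id_C\otimes1_D\otimes\id_D]=z_C\otimes\id_D=0 .
\end{align*}
Composing with $\beta^{-1}\circ[\id_A\otimes1_Q]$ shows that the inclusion $S\to S\otimes Q\otimes D$ annihilates $x_0$.

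The algebra $Q\otimes D$ is unital, simple and nuclear and has a unique trace. So $B'=B\otimes Q\otimes D$ is in $\cA_c$ and $T(B')=T(B)$. The inclusion $B\to B'$ extends to a homomorphism $M\to\ol{B'}$ whose range commutes with the canonical copy of $Q\otimes D$. By 2.2(a) there is an isomorphism $\ol{B'}\to M$ inducing the identification of the traces. We obtain a homomorphism $M\otimes Q\otimes D\to M$ whose restriction $\rho:M\to M$ preserves every $\tau\in T(B)$. By 2.2(a), $\rho$ is approximately unitarily equivalent to $\id_M$ in $\|\cdot\|_2$. By 3.3, $\rho|_S$ has the same class as the inclusion of $S$. Hence $x=[\rho|_S]\circ x_0$, and this is zero because $\rho|_S$ factors through $S\otimes Q\otimes D$.
\QED

\num{7.8. Theorem}
{\it Let $A,B\in\cA$, and suppose that $A$ has property {\rm(R)}. Let $\kappa\in KK(A,B)$ be invertible, and let $\gamma:\wT(B)\to\wT(A)$ be an isomorphism of topological cones. The pair $(\kappa,\gamma)$ is induced by an isomorphism $A\to B$ if and only if it preserves the scale and
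\begin{equation}\label{pairing}
\gamma(\tau)(g)=\tau(\kappa_*g)\qquad(\tau\in\wT(B),\ g\in K_0(A)).
\end{equation}}

\pf
The conditions are clearly necessary. Conversely, take a reduction. Property (R) and (\ref{pairing}) pass to it by Morita equivalence. Lemma 7.7 shows that $[j_{B_0}]\circ\kappa_0-[\gamma_0]=0$, and 7.5(2) applies.
\QED

\num{7.9. Corollary}
{\it Let $A$ and $B$ be infinite dimensional unital separable simple nuclear \CA s of tracial rank at most one. Then $A\cong B$ if and only if there are an invertible $\kappa\in KK(A,B)$ with $\kappa_*[1_A]=[1_B]$ and an affine homeomorphism $\gamma:T(B)\to T(A)$ such that $[j_B]\circ\kappa=[\gamma]$. If $A\otimes Q$ satisfies the UCT, this equation may be replaced by {\rm(\ref{pairing})}.}

\pf
Such algebras have traces and are tracially approximately divisible (\cite[4.4 and 5.4]{Ln}). So they are $\Z$-stable (\cite[Theorem 4.1]{HO}). Apply 7.5 and 7.8.
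\QED

\medskip
If $A$ and $B$ satisfy the UCT, every isomorphism of their $K$-groups lifts to a $KK$-equivalence (\cite{RS}). Thus 7.9 contains \cite[10.10]{Ln}, and 7.8 contains the classification of the UCT algebras in $\cA$ by their Elliott invariants.

\num{7.10. Remark}
If $B\in\cA_c$ has $n$ extremal tracial states, then $\ol B$ is the direct sum of $n$ copies of the hyperfinite II$_1$ factor $R$, and compatibility consists of $n$ equations in $KK(A,R)$. In particular, two unital algebras in $\cA$ with unique trace are isomorphic exactly when some unit-preserving $KK$-equivalence matches the classes of their tracial GNS representations.

We do not know whether (\ref{pairing}) implies compatibility for every $A\in\cA$. By 7.5, this is equivalent to the assertion that every pair $(\kappa,\gamma)$ as in 7.5 which satisfies (\ref{pairing}) is induced by a stable isomorphism. A positive answer would prove \cite[Conjecture D]{Sc2} in full. By 7.8, a counterexample to that conjecture would give a separable nuclear $Q$-stable \CA\ which fails the UCT.

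\end{document}
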